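\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\L{{\mathcal L}}
\def\H{{\mathcal H}}
\def\N{{\mathcal N}}
\def\Q{{\mathcal Q}}
\def\S{\Sigma}
\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}
\def\fg{{\mathfrak g}}
\def\fsl{{\mathfrak{sl}}}
\def\noi{\medskip\noindent}

\begin{document}

\title[Monodromy of the Verlinde Bricks]{Involutions on Moduli Spaces and the Monodromy of the Verlinde Bricks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Andersen and Masbaum lifted the $2$-torsion points of the Jacobian of a curve to involutions of its rank $2$ Verlinde spaces. At even level $k$, the joint eigenspaces are called bricks. We prove that the connected monodromy group of the Verlinde spaces is the full product of the special unitary groups of the bricks. This holds in degree zero and in degree one, in every genus $g\geq 6$, and at every even level $k\geq 12$ other than $16$ and $28$. At these two levels it fails in degree zero. As a consequence, the involutions span the commutant of every finite index subgroup of the mapping class group, and of the Torelli group. They are themselves monodromy operators, and the Andersen--Masbaum isomorphism with the skein-theoretic TQFT can be chosen canonically up to two scalars.
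\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction and Motivation.}

The $2$-torsion points of the Jacobian of a curve $\S$ act on the moduli spaces of rank $2$ bundles with fixed determinant. In \cite{AM}, Andersen and Masbaum chose lifts of these involutions to the determinant line bundle, found the relations among them, and computed their traces on the Verlinde spaces. They deduced that the Verlinde spaces are isomorphic to the TQFT-vector spaces of \cite{BHMV} as representations of a finite group, and that at even level they split into `bricks'.

An isomorphism found by comparing characters can be altered by an arbitrary automorphism of each brick. Nor do the characters tell us whether the involutions are all the natural symmetries there are, or whether a brick carries some further structure. Both questions become precise when the curve varies, because the Verlinde spaces then carry a projectively flat connection. In this paper we show that its connected monodromy group is as large as the involutions allow: it is the product of the special unitary groups of all $2^{2g}$ bricks. So even on a finite cover of the moduli space of curves, no brick has a flat splitting, a flat tensor factorization or a flat bilinear form, and no two bricks are isomorphic or dual.

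Here is the earlier work that we know of. The trace formulas of \cite{AM} have been extended to other groups, for instance by Oprea \cite{Op} and Meinrenken \cite{Me}. Laszlo \cite{La} and Andersen and Ueno \cite{AU} identified the monodromy with the skein-theoretic representation of the mapping class group. This representation is irreducible when $k+2$ is prime (Roberts \cite{Ro}), and when there is a marked point of color one (Koberda and Santharoubane \cite{KS}). For even $k\geq4$, Andersen and Fjelstad \cite{AF} constructed two invariant summands, and three when $k=10,16,28$. They conjectured that the summands are irreducible at high level. Korinman \cite{Ko} proved this in genus two when $k+2$ is twice an odd prime, and at five levels in genus three. Density theorems were proved by Freedman, Larsen and Wang \cite{FLW} for braid groups, and by Larsen and Wang \cite{LW} for the $SO(3)$-theory at prime order. Detcherry, Godfard and Santharoubane \cite{DGS} have recently taken the $SO(3)$ results further. The $SO(3)$-theory belongs to odd $k$, where there are no bricks and the twisted space is zero.

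The difficulty at composite $k+2$ is that the eigenvalue of a Dehn twist does not determine the color. We get around it by a version of Euclid's algorithm for the colors of a graph in a handlebody. It shows that the stabilizer of the vacuum vector in a brick is irreducible on the orthogonal complement. The monodromy group is then transitive on the projective space of the brick. Starting from the vacuum vector is an idea we take from \cite{Ro,Ko}.

Definitions are collected in section \ref{prel} and the results are stated in section \ref{smr}. Section \ref{bhmv} reduces them to a theorem in skein theory, whose proof takes up the rest of the paper.

\section{Basic definitions and notation.}\label{prel}

Let $\S$ be a smooth projective complex curve of genus $g$ with a point $p$. Let $M$ and $M'$ be the moduli spaces of semi-stable rank $2$ bundles with determinant $\mathcal O$ and $\mathcal O(p)$, and let $\L$, $\L'$ be the ample generators of their Picard groups. For even $k$, the {\em untwisted} and {\em twisted} Verlinde spaces are
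$$Z_k(\S)=H^0(M,\L^k),\qquad Z'_k(\S)=H^0(M',{\L'}^{k/2}).$$
We write $Z$ for either of them, and put
$$r=k+2,\qquad \theta_c=e^{2\pi i\,c(c+2)/4r},\qquad d_c=\frac{\sin(\pi(c+1)/r)}{\sin(\pi/r)}\qquad(0\le c\le k).$$

\noi{\bf The involutions and the bricks.} Identify the $2$-torsion of the Jacobian with $H_1(\S;\Z/2)$. For $\a$ in this group, let $R_\a$ be the involution of $Z$ which is denoted in \cite{AM} by $\rho_a^{\otimes k}$ (with $2a=\a$) in the untwisted case, and by ${\rho'_\a}^{\otimes k/2}$ in the twisted case. The main theorems of \cite{AM} give
\begin{equation}\label{am}
R_\a R_\b=(-1)^{(k/2)\,\a\cdot\b}R_{\a+\b},\qquad \operatorname{Tr}R_\a=\pm(r/2)^{g-1}\quad(\a\neq0).
\end{equation}
Let $\Q$ be the set of functions $q\colon H_1(\S;\Z/2)\to\{\pm1\}$ which satisfy the same multiplication rule. These are the characters if $k\equiv0$ mod $4$. If $k\equiv2$ mod $4$ they are the quadratic forms, even or odd according to their Arf invariant. The {\em brick} $Z(q)$ is the subspace on which each $R_\a$ acts as $q(\a)$.

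\noi{\bf The monodromy group.} By \cite{BL}, $Z$ is the space of level $k$ conformal blocks for $\fsl_2$, with weight $0$ (untwisted) or $k$ (twisted) at $p$. We give it the projectively flat connection of \cite{TUY}; for the comparison with Hitchin's connection see \cite{La}. We obtain a projective representation of the mapping class group of $(\S,p)$, which is unitary by \cite{AU}. Normalize the Dehn twist $T_\g$ about a simple closed curve $\g$ to act as $\theta_c$ on the summand of weight $c$ in the factorization along $\g$. Let $G\subset U(Z)$ be the group generated by the $T_\g$. The {\em connected monodromy group} $G^0$ is the identity component of the closure of $G$.

\section{Statement of the main results.}\label{smr}

{\em From now on, $k$ is even, $k\geq12$, and $k\neq16,28$.} Equivalently, $r$ is even, $r\geq14$ and $r\neq18,30$. In the following three statements $g\geq6$, and $Z$ is either $Z_k(\S)$ or $Z'_k(\S)$.

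\begin{theorem}\label{main}
The connected monodromy group is
$$G^0=\prod_{q\in\Q}SU(Z(q)).$$
\end{theorem}

\begin{corollary}\label{comm}
Let $\Gamma$ be a subgroup of finite index in the mapping class group or in the Torelli group. Every endomorphism of $Z$ commuting with $\Gamma$ is a linear combination of the $R_\a$. If $\Gamma$ acts trivially on $H_1(\S;\Z/2)$, the bricks are irreducible and pairwise inequivalent under $\Gamma$.
\end{corollary}

The comparison theorem of \cite{AM} now takes the following sharper form.

\begin{theorem}\label{iso}
If $\g$ is a non-separating simple closed curve of class $\a$, then $R_\a=T_\g^{2k+4}$. There is an isomorphism from $Z$ to the corresponding TQFT-vector space of \cite{BHMV} which commutes with all Dehn twists and sends each $R_\a$ to the involution $\tau_\g$ of that theory. It is unique up to one scalar for each of the two orbits of $Sp(2g;\Z/2)$ on $\Q$.
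\end{theorem}

\noi{\bf Note.} For $k=10,16,28$, the space $Z_k(\S)$ has three non-zero invariant summands \cite[Theorem 2]{AF}, so theorem \ref{main} is false there. For $k=4$ the monodromy is finite \cite{BBMP}. We do not treat $k=6,8$. We also do not know the best bound on the genus. In the untwisted case our proof works for $g\geq5$, and for $g\geq4$ if $4$ divides $k$.

\begin{remark}
The proofs are arranged as follows. Section \ref{four} studies invariant subspaces for a four-holed sphere. Section \ref{euclid} uses them to find a small spanning set of the TQFT-vector space. Section \ref{vac} proves density on each brick containing a vacuum vector. Section \ref{local} shows that the Lie algebras so obtained act on nothing else, and section \ref{rest} uses this to treat the odd and the twisted bricks.
\end{remark}

\section{Relationship with the \cite{BHMV}-theory.}\label{bhmv}

We use the unitary TQFT of \cite{BHMV} with $A=-e^{2\pi i/4r}$. (Other orientation conventions conjugate $A$, which affects nothing below.) For a surface $S$, possibly with marked points colored in $\{0,\dots,k\}$, it provides a Hilbert space $V(S)$ with the following properties \cite{BHMV,MV}.

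A pants decomposition gives an orthonormal basis indexed by the admissible colorings of the dual graph. A triple $(a,b,c)$ is admissible if $a+b+c$ is even and at most $2k$, and $|a-b|\le c\le a+b$. Edges of color $0$ may be erased, and their ends may be slid along the graph. On vectors of color $c$ along a curve $\g$, the twist $T_\g$ acts as $\theta_c$, the curve operator $z_\g$ acts as $-2\cos(\pi(c+1)/r)$, and the involution $\tau_\g$ acts as $(-1)^c$. Thus
\begin{equation}\label{tau}
\tau_\g=T_\g^{2r}.
\end{equation}
If $\g$ runs once along a simple cycle of the graph, then $\tau_\g$ replaces each color $c$ on the cycle by $k-c$, up to a phase. If there is at most one marked point, the $\tau_\g$ depend only on the class of $\g$ mod $2$ and multiply as in (\ref{am}). We call their joint eigenspaces $V(q)$ bricks as well.

Let $V$ be the space of a surface of genus $g$ with no marked point, or with one point of color $k$. Define $G$ and $G^0$ as before, and let $\fg$ be the complexified Lie algebra of $G^0$. The $\tau_\g$ generate a finite normal subgroup of $G$, so $\fg$ preserves each brick. For a subspace $F$, we regard $\fsl(F)$ as acting by zero on $F^\perp$.

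\begin{theorem}\label{skein}
If $g\geq6$, then $\dim V(q)\geq3$ and $\fsl(V(q))\subset\fg$ for every $q\in\Q$.
\end{theorem}

\begin{proof}[Proof of the results of section \ref{smr}, assuming theorem \ref{skein}]
By \cite[Theorem 1.1]{AU}, the modular functor of conformal blocks is isomorphic to the skein-theoretic one. (The Homfly theory for $N=2$ used there differs from the Kauffman bracket by a sign for each link component.) So we may identify $Z$ with $V$, compatibly with the $T_\g$.

The scalars in $G$ form a finite group, as one sees by taking determinants. The mapping classes acting trivially on $H_1(\S;\Z/2)$ form a group with finite abelianization \cite[Prop.~5.2]{Ha}. Hence $G^0$ has determinant one on each $V(q)$, and $G^0=\prod SU(V(q))$.

We need the known fact that the $R_\a$ are flat (see \cite{AM,Bel}). Here is the argument, in a form covering both degrees. Put $\S^\circ=\S-p$. The $SL_2$-bundle $L_\a\oplus L_\a$ is trivial on $\S^\circ$, also locally in families. A trivialization gives an element $\psi$ of the loop group at $p$ which normalizes $\fsl_2(\mathcal O(\S^\circ))$. Under the uniformization of \cite{BL}, $R_\a$ is induced by a lift of $\psi$. Up to scalars, the connection is given by the operator implementing a lift $D$ of a vector field on the base to the family of curves $\S^\circ$. Conjugation by $\psi$ changes this operator by a scalar and by $-(D\psi)\psi^{-1}\in\fsl_2(\mathcal O(\S^\circ))$, which acts as zero on conformal blocks. So $R_\a$ is projectively flat. Being an involution, it is flat.

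Thus $fR_\a f^{-1}=R_{f(\a)}$ for $f\in G$. In particular $R_\a$ commutes with $G^0$, and so acts on $V(q)$ by a sign $\phi(q)(\a)$. By (\ref{am}), $\phi$ is an $Sp(2g;\Z/2)$-equivariant map $\Q\to\Q$. The character $\phi(q)/q$ is fixed by the stabilizer of $q$. If $q$ is a quadratic form, this forces $\phi(q)=q$. If $\Q$ consists of characters, $\phi$ is the identity or is constant equal to $1$, and the trace formula in (\ref{am}) excludes the second case. Hence $R_\a=\tau_\g$ and $Z(q)=V(q)$. This proves theorem \ref{main}. It also proves theorem \ref{iso}, by (\ref{tau}) and Schur's lemma.

The image of $G^0$ in $\prod PU(Z(q))$ is the whole group, so the closure of the image of the Torelli group is a normal subgroup of this product. It projects non-trivially to each factor. Indeed, the vectors used in sections \ref{vac} and \ref{rest} show that each brick has a separating curve on which the colors $0$ and $2$ both appear, and $\theta_2\neq1$. So the closure is the whole product. The same holds for subgroups of finite index, and corollary \ref{comm} follows.
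\end{proof}

\section{The four-holed sphere.}\label{four}

Let $V(a_1,a_2,a_3,a_4)$ be the space of a four-holed sphere, and $N$ its dimension. Choose curves $s,t,u$, meeting pairwise twice, which realize the three pairings of the holes. We call them {\em channels}, and let $s$ separate $a_1,a_2$ from $a_3,a_4$. The lantern relation says that the product of $T_s,T_t,T_u$, in a suitable order, is $\prod\theta_{a_i}$.

The channel $s$ has a basis $e^s_c$. Here $c$ runs through the {\em range} from $\max(|a_1-a_2|,|a_3-a_4|)$ to
$$\min(a_1+a_2,\ a_3+a_4,\ 2k-a_1-a_2,\ 2k-a_3-a_4)$$
in increments of $2$, which we call {\em steps}. The other channels are similar. The fusion formulas of \cite{MV} show that the transition matrices can be taken real. They also show that the curve operator of one channel is tridiagonal in the basis of any other, with all entries next to the diagonal non-zero. In $V(a,a,b,b)$ they give
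\begin{equation}\label{fus}
|\langle e^s_0,e^t_c\rangle|^2=d_c/(d_ad_b).
\end{equation}

The {\em $s$-support} of a vector or subspace is the set of $c$ such that it is not orthogonal to $e^s_c$. A subspace is {\em invariant} if it is non-zero and stable under $T_s,T_t,T_u$.

\begin{lemma}\label{gap}
Suppose $v\neq0$ has a support of $m$ elements in one channel. In each other channel, its support comes within $m-1$ steps of both ends of the range, and consecutive elements are at most $2m$ steps apart.
\end{lemma}

\begin{proof}
Say $P(z_t)v=0$ with $\deg P=m$. In the $s$-basis, $P(z_t)$ has non-zero entries $m$ steps from the diagonal, and none further out. Let $c$ be in the $s$-support. If $c-2m$ is in the range, the coefficient of $e^s_{c-2m}$ in $P(z_t)v$ can vanish only if the support meets $[c-4m,c)$. The same argument applies upwards.
\end{proof}

We apply this to eigenvectors of the twists. If $U$ is invariant and at most $\lambda+1$ colors in its $u$-support have the same twist, then its $s$- and $t$-supports come within $\lambda$ steps of the bottom of their ranges.

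\begin{lemma}\label{twist}
Colors one step apart have different twists. Colors two steps apart have equal twists only if they are $k/2\pm2$. If $\lambda+1$ colors of the same parity have equal twists, they span at least $3\lambda-1$ steps. They span more than $3\lambda$ steps if $\lambda\geq2$ and they lie in $[3,k-3]$.
\end{lemma}

\begin{proof}
We have $\theta_c=\theta_{c+2d}$ if and only if $r$ divides $d\mu$, where $\mu=c+d+1$ lies strictly between $0$ and $r$. This gives the first three assertions. For consecutive gaps $d,d'$ we have $\mu'-\mu=d+d'$. If $d+d'\le6$, it follows that $\{d,d'\}$ is $\{2,3\}$, $\{3,3\}$ or $\{2,4\}$, with $r=30$, $18$ or $24$ respectively. In the last case the colors are $1,9,13$ or $9,13,21$, which do not lie in $[3,k-3]$. So two consecutive gaps add up to at least $7$. As at most one gap equals $2$, the last assertion follows.
\end{proof}

If $T_s$ and $T_t$ have simple spectrum, then $z_s$ and $z_t$ are polynomials in them, and the space is irreducible. In particular this is so when $N\le2$.

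\begin{lemma}\label{small}
For $a=1,2$, the identity component of the closure of $\langle T_s,T_t\rangle$ acts irreducibly on $V(a,a,a,a)$.
\end{lemma}

\begin{proof}
The ratios of eigenvalues of $T_s$ or $T_t$ are among the numbers $e^{\pm2\pi ij/r}$, $j=2,4,6$. So the group is irreducible. To see that its projective image is infinite, we pass to a Galois conjugate (cf.\ \cite{Ma}). One of $r/2-1$, $r/2-2$ is prime to $r$, and both lie between $r/3$ and $r/2$. The corresponding conjugate of $d_2$ is negative, which makes the invariant Hermitian form indefinite. This is impossible for an irreducible group with finite projective image.

The identity component is thus not scalar. If it were reducible then, as $N$ is $2$ or $3$, the group would permute $N$ independent lines transitively. One of $T_s,T_t$ would have two eigenvalues with ratio of order $2$ or $3$, and in the second case all its ratios would have order $3$. Neither happens for $r\geq14$.
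\end{proof}

\begin{lemma}\label{aabb}
Let $1\le b\le a\le k/2$. An invariant subspace of $V(a,a,b,b)$ has a color less than $a$ in its $t$- or $u$-support.
\end{lemma}

\begin{proof}
Both ranges run from $a-b$ to $a+b$. The $t$-support contains a color $\le a-b+2\lambda$, where $3\lambda-1\le b$. This is less than $a$ unless $b=2$ and $\lambda=1$. In that case the $u$-support contains $a-2$.
\end{proof}

\begin{lemma}\label{aaaa}
Let $3\le a\le k/2$, and let $U\subset V(a,a,a,a)$ be invariant with $0$ in its $s$-support. Then its $s$- or $t$-support contains a color $c$ with $0<c<a$.
\end{lemma}

\begin{proof}
Suppose not. The projection $v$ of $e^s_0$ to $U$ is fixed by $T_s$. So its $s$-support consists of colors $2y_i$ with
$$0=y_0<\dots<y_{m-1}\le a,\qquad r\mid y_i(y_i+1).$$
Put $L=\lceil a/2\rceil-1$. Then $v$ is orthogonal to $e^t_2,\dots,e^t_{2L}$. By tridiagonality, every real polynomial $f$ of degree at most $L$ satisfies
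\begin{equation}\label{quad}
\langle f(z_s)v,e^t_0\rangle=\langle v,e^t_0\rangle\,\langle f(z_s)e^t_0,e^t_0\rangle .
\end{equation}
Take $f$ with a double zero at the eigenvalue of $z_s$ on each color $2y_i$, except for a simple zero if this color is an end of the range. Then $f(z_s)v=0$. The last factor in (\ref{quad}) is non-zero by (\ref{fus}), since $f$ has constant sign on the spectrum and does not vanish at the color $2$. So either $L<\deg f$, or $\langle v,e^t_0\rangle=0$. In the second case $L\le m-2$ by lemma \ref{gap}. In both cases $a\le4m-2$, and $a\le4m-4$ if $y_{m-1}=a$. Hence $m\geq2$ and $y_{m-1}\le4m-3$.

Modulo each prime power in $r$, every $y_i$ is $0$ or $-1$. If $m\geq3$, then $r$ has at least three prime factors, and some gap $d=y_{i+1}-y_i$ satisfies $2\le d\le4$. Each prime power in $r$ divides $d-1$, $d$ or $d+1$, so $r=60$. But then the $y_i$ lie in $\{0,15,20,24\}$, contradicting $y_{m-1}\le4m-3$. So $m=2$ and $y_1\le5$, which forces $r=20$, $y_1=4$ and $a\in\{4,5,6\}$.

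It remains to exclude this case. For $y=0,\dots,6$, the residues of $y(y+1)$ mod $20$ are $0,2,6,12,0,10,2$. The color $2$ is not in the $s$-support of $U$. So if $2y$ is in it and $y\in\{2,3,5,6\}$, then $e^s_{2y}\in U$, and hence $e^s_{2y}\perp e^t_2$. Now $e^t_2$ is proportional to $(z_s-\kappa)e^t_0$, where
$$\kappa=\langle z_se^t_0,e^t_0\rangle=-2\cos^2(\pi(a+1)/20)/\cos(\pi/20).$$
So we would have
$$\cos\tfrac{\pi y}{10}+\cos\tfrac{\pi(y+1)}{10}=1+\cos\tfrac{\pi(a+1)}{10}.$$
To two decimals, the left side is $1.40$, $0.90$, $-0.31$ or $-0.90$, and the right side is $1$, $0.69$ or $0.41$. Hence $T_s=1$ on $U$, and likewise $T_t=1$. The lantern relation gives $T_u=e^{2\pi i\,a(a+2)/20}$ on $U$. But $a(a+2)\equiv4,15,8$ is not among the residues listed.
\end{proof}

\section{Euclid's algorithm in a handlebody.}\label{euclid}

Let $S$ be a surface of genus $h$, possibly with colored points, bounding a handlebody $H$. A {\em meridian} is a simple closed curve bounding a disk in $H$. A {\em cut system} is a set of $h$ disjoint meridians with connected complement. Let $\H$ be the closure of the group generated by the meridian twists, and $\H^0$ its identity component. A {\em standard vector} is a basis vector for a pants decomposition by meridians. It {\em occurs} in a subspace if it is not orthogonal to it.

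A non-zero subspace $U\subset V(S)$ is {\em stable} if it is preserved by $\H$ and by all $\tau_\g$. Suppose a standard vector occurs in $U$, and fix all its colors except that of one edge which is not a loop. This defines a summand $V(a_1,a_2,a_3,a_4)$, and $U$ projects to an invariant subspace of it. Every color in one of the three supports of this subspace gives a standard vector occurring in $U$.

We say that {\em the pair $(a,b)$ occurs} if $a$ and $b$ are the colors of two members of a cut system in an occurring standard vector. Using the $\tau_\g$, we may replace $a$ by $k-a$ or $b$ by $k-b$. If $(a,0)$ occurs, we can slide both ends of the $0$-colored edge onto the $a$-colored one, making it a {\em chord}. The vector then becomes $e^s_0$ in a summand $V(a,a,a,a)$. We name the channels so that $u$ is the separating one. A color $c$ in the $s$- or $t$-support then gives the pair $(a,c)$.

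\begin{lemma}\label{step}
Assume $h\geq3$, or $h=2$ and there are no marked points. Let $U$ be stable. If $(a,b)$ occurs with $1\le b\le a\le k/2$, then $(a',b)$ occurs for some $a'<a$.
\end{lemma}

\begin{proof}
For $h=2$ this is lemma \ref{aabb}. Let $h\geq3$, and suppose the conclusion fails. Add a point of color $0$ if necessary. We can then choose a graph containing our two edges and a cycle, the {\em rim}, with exactly five edge ends attached to it. In cyclic order, these are a bridge carrying the rest of the graph, and then the four ends of our two edges, alternately. Let $c_1,\dots,c_4$ be the colors of these four ends, and $x_0,\dots,x_4$ the colors of the rim, starting from the bridge. Put
$$\sigma_i=x_i-x_{i-1}\in[-c_i,c_i],\qquad \Delta_i=\sigma_i+\sigma_{i+1}.$$
An occurring standard vector of this shape will be called a {\em configuration}. Moving the first end across the bridge gives a configuration with rim colors $x_1,\dots,x_4,x_5$ for some $x_5$. We call this a {\em rotation}. One can also rotate backwards.

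Consider the four-holed sphere around the edge $x_i$, for $i=1,2,3$. Let $t$ be the channel of this edge, $u$ the channel in which the two ends are interchanged, and $s$ the one in which they are fused. Each of these curves, and the meridian of each rim edge, extends to a cut system together with the meridian of color $b$. So all rim colors, and all three supports, lie in $[a,k-a]$. Therefore the $s$-range runs from $s_0=\max(a-b,|\Delta_i|)$ to $a+b$. At the bottom of the $t$-range we have $\sigma_{i+1}=c_{i+1}$ if $\Delta_i\geq a-b$, and $\sigma_i=-c_i$ if $\Delta_i\le b-a$.

\noi{\bf Claim.} {\em There are $\epsilon,\epsilon'\geq0$ with $2\epsilon<b$ and $\epsilon+\epsilon'<b$ such that, for every configuration and every $i$, we have $|\Delta_i|\geq a-\epsilon$, and the $t$-support contains a color exceeding the bottom of its range by at most $\epsilon'$.}

\medskip
Let $\lambda+1$ be the largest number of colors with equal twists in any of the $u$-supports. By lemma \ref{gap}, we always have $s_0\geq a-2\lambda$, and so $2(N-1)\le b+2\lambda$. If $b>4\lambda$, we may take $\epsilon=\epsilon'=2\lambda$. If $\lambda\geq2$, lemma \ref{twist} gives first $a\geq b\geq4\lambda-2\geq3$, and then $b>4\lambda$. This leaves $\lambda=1$ and $b=2,3,4$.

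Call a sphere {\em bad} if $s_0<a$. Its $s$-support then misses $s_0$. So each eigenvector of $T_t$ or $T_u$ in the invariant subspace has two colors in its support for that channel.

Let $b=3$. By parity, either $N\le2$, or $s_0=a-1$, $N=3$ and the sphere is bad. In both cases the $t$-support contains the bottom. Take $\epsilon=1$, $\epsilon'=0$.

Let $b=4$. A bad sphere has $s_0=a-2$ and $N=4$. Among four consecutive colors at most one pair has equal twists. So $T_t$ and $T_u$, and hence $T_s$, are scalar on the invariant subspace, and the $t$- and $u$-supports have two elements. By lemma \ref{gap}, the $s$-support is not a single color. So it is $\{a,a+4\}$, and $a+2=k/2$. All three supports lie in $[a,k-a]$, so they all equal $\{a,a+4\}$. The parities of the $t$- and $u$-ranges show that $a$ is even, and $a-2=|\Delta_i|\le4$. As $k\neq16$, we get $a=4$ and $k=12$, with boundary colors $4,4,6$ and one of $4,8$. Since $\theta_8=\theta_4$, the lantern relation gives $\theta_6=1$, which is false. So no sphere is bad. Take $\epsilon=0$, $\epsilon'=2$.

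Let $b=2$. A bad sphere has $N=3$, and its $t$- and $u$-ranges are centered at $x_{i-1}$ and $x_{i+1}$ in some order. By lemma \ref{twist}, $x_{i-1}=x_{i+1}=k/2$, and the $t$-support is $\{k/2\pm2\}$. After rotating and possibly reversing the order, we may assume $i=1$ and $c_1=c_3=2$. In any such configuration with $x_0=x_2=k/2$, both values $x_1=k/2\pm2$ occur with the other colors fixed. The sphere around $x_2$ is then not bad, so $x_3$ differs from both values. Hence $x_3=k/2$. So the $t$-support of the sphere around $x_3$ is $\{k/2\}$. That sphere is therefore not bad, so it has $N\le2$ and full support. But its $t$-range contains one of $x_2\pm2$, a contradiction. So no sphere is bad, and we take $\epsilon=\epsilon'=0$. The claim is proved.

\medskip
Next we show that $\Delta_1$ and $\Delta_2$ have the same sign. If not, we may assume $\Delta_1>0>\Delta_2$, after applying the involution along the rim. Lowering $x_1$ gives a configuration with $\sigma'_2\geq c_2-\epsilon'$. In it,
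$$\Delta'_2=\sigma'_2+\sigma_3\geq b-a-\epsilon'>-(a-\epsilon).$$
By the claim, $\Delta'_2\geq a-\epsilon$, and so $\sigma_3\geq-\epsilon$. Lowering $x_2$ instead gives $\sigma''_2\le-c_2+\epsilon'$ and $\Delta''_1<a-\epsilon$. Hence $\Delta''_1\le-(a-\epsilon)$, and so $\sigma_1\le\epsilon$. Then
$$2(a-\epsilon)\le\Delta_1-\Delta_2=\sigma_1-\sigma_3\le2\epsilon,$$
contradicting $2\epsilon<b\le a$.

Rotating indefinitely, we obtain an infinite sequence of colors $x_i$ such that the differences $x_{i+2}-x_i$ are non-zero and all of one sign. This is absurd.
\end{proof}

Let $\N$ be the span of the standard vectors with all colors in $\{0,k\}$. If $S$ has one marked point, $\N$ is zero unless the color of that point is $0$. In the latter case, $\N$ has as a basis the $2^h$ translates under the $\tau_\g$ of the {\em vacuum vector} $v_0$, whose colors are all $0$. The group $\H^0$ acts trivially on $\N$.

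Call a standard vector {\em special} if some cut system in its pants decomposition has one member of color $1$ or $2$, and at least $h-2$ members of color $0$. If there are no marked points, a {\em core vector} $v_a$ is the vector for which some cut system has colors $(a,0,\dots,0)$.

\begin{proposition}\label{span}
(i) If $S$ has no marked points and $h\geq2$, then $V(S)$ is spanned by $\N$ and the $\tau$-translates of the core vectors of colors $1$ and $2$.

(ii) If $S$ has one marked point and $h\geq3$, then $V(S)$ is spanned by $\N$ and the $\tau$-translates of the special vectors. Moreover, $\N$ is the space of all vectors fixed by $\H^0$.
\end{proposition}

\begin{proof}
Suppose the orthogonal complement $U$ of the span is non-zero. It is stable. Repeated use of lemma \ref{step} produces a pair with an entry $0$. Project $U$ to the summand where that meridian has color $0$. We get a stable subspace for a surface of smaller genus, still orthogonal to the listed vectors. So we may assume $h=2$ in (i), and $h=3$ in (ii).

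In this genus too, a cut system with a color $0$ occurs. Since $U\perp\N$, its other colors do not all lie in $\{0,k\}$. Let $a\geq1$ be minimal such that $(a,0)$ occurs. Then $3\le a\le k/2$. By lemma \ref{aaaa}, applied to a chord, some $(a,c)$ with $0<c<a$ occurs. Use lemma \ref{step} to lower the larger entry until it becomes $0$. The other entry then lies between $1$ and $c$, contradicting minimality.

Finally, a special vector lies in a summand $V(1,1,1,1)$ or $V(2,2,2,2)$ given by a chord. By lemma \ref{small}, it is orthogonal to every vector fixed by $\H^0$, and so are its $\tau$-translates.
\end{proof}

\begin{lemma}\label{link}
Let $S$ have no marked points and $h\geq2$. All core vectors of color $2$ generate the same $\H^0$-module. So do all core vectors of color $1$ whose cores have a given class in $H_1(H;\Z/2)$.
\end{lemma}

\begin{proof}
Any two pants decompositions by meridians are joined by a sequence of changes of channel. Indeed, cut systems are connected by handle slides, and the pants decompositions of a planar surface are connected by such changes \cite{HT}. By lemma \ref{small}, the standard vectors with all colors equal to $2$ therefore generate the same module. From any $v_2$ we reach such a vector by adding chords one at a time.

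For color $1$, use the unique coloring of each graph by $0$ and $1$ which represents the given class. A change of channel takes place either in a one-dimensional summand or in $V(1,1,1,1)$.
\end{proof}

\section{Bricks containing a vacuum vector.}\label{vac}

Let $S$ have genus $h\geq4$ and no marked points. Say that $q$ is {\em adapted} to $H$ if $q=1$ on all meridians, and of {\em vacuum type} if it is adapted to some handlebody. All characters and all even quadratic forms are of vacuum type. Write $v_{a,q}$ for the projection of $v_a$ to $V(q)$. If $q$ is adapted, then $v_{a,q}$ is zero for odd $a$, and has norm $2^{-h/2}$ for even $a\neq k/2$.

\begin{proposition}\label{dense}
If $q$ is of vacuum type and $B=V(q)$, then the image of $\fg$ in $\operatorname{End}(B)$ contains $\fsl(B)$.
\end{proposition}

\begin{proof}
Let $q$ be adapted to $H$. Fix a cut system $\a_1,\dots,\a_h$, and let $v_a$ have color $a$ on $\a_1$. Let $E$ be the orthogonal projector onto the vectors whose colors on $\a_2,\dots,\a_h$ lie in $\{0,k\}$. Apply proposition \ref{span}(ii) to the last $h-1$ handles, with all boundary colors. It shows that $E$ is the average over a closed subgroup of $\H^0$. Make the edge of $\a_2$ a chord of the edge of $\a_1$, so that $\a_2$ is the channel $s$. Replacing $\a_2$ by the channel $t$ gives a second such projector $E'$.

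The non-zero $v_{a,q}$ with $a\le k/2$ form a basis of $EB$, and $EE'E$ is diagonal in it. For $a<k/2$, the relevant ranges contain only one of the colors $0,k$, and the eigenvalue is $d_a^{-2}$ by (\ref{fus}). For $a=k/2$ they contain both, and the corresponding $2\times2$ block of the transition matrix has entries $\pm1/d_{k/2}$. So the eigenvalue is $j\,d_{k/2}^{-2}$ with $j\in\{0,2,4\}$. This equals $d_2^{-2}$ only if $j\sin^2(3\pi/r)=1$, that is, if $r=12$ or $18$. Hence the projector $\Pi$ of $B$ onto $\C v_{2,q}$ is a real polynomial in $EE'E$. It preserves every $\H^0$-invariant real subspace of $B$.

Let $B'$ be the orthogonal complement of $v_{0,q}$ in $B$. By proposition \ref{span}(i) and lemma \ref{link}, $v_{2,q}$ generates $B'$ under $\H^0$. A non-zero submodule of $B'$ is thus not orthogonal to $v_{2,q}$, so it contains $v_{2,q}$. Therefore $B'$ is irreducible. Its dimension is at least $3$, by lemma \ref{small}.

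Let $\Theta\subset B'$ be the real tangent space at $[v_{0,q}]$ to the $G^0$-orbit in $\mathbb P(B)$. It is invariant under $\H^0$ and under $T_{\a_1}^2$. Suppose $\Theta=0$. Then $\C v_{0,q}$ is the only $G^0$-invariant line in $B$, so it is preserved by every $T_\g^2$. But along the longitude of a handle, $v_{0,q}$ has components of all colors of one parity, and $\theta_0^2\neq\theta_2^2$, $\theta_1^2\neq\theta_3^2$. So $\Theta\neq0$.

Now $\Pi\Theta$ is a non-zero real subspace of $\Theta\cap\C v_{2,q}$. Since $T_{\a_1}^2$ multiplies it by the non-real number $\theta_2^2$, we get $\C v_{2,q}\subset\Theta$, and so $\Theta=B'$. Thus $G^0$ is transitive on $\mathbb P(B)$. A closed connected subgroup of $PU(n)$ which is transitive on $\mathbb P^{n-1}$ is either $PU(n)$ or the projective symplectic group (see \cite{On}). In the second case the stabilizer of a point fixes another point. This is excluded because $B'$ is irreducible.
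\end{proof}

\section{The Lie algebra of a subsurface.}\label{local}

Now let $\S$ be any surface with colored points, and $S\subset\S$ an unmarked subsurface of genus $h\geq4$ with one boundary curve. The summand of $V(\S)$ where $\partial S$ has color $0$ is $V_h\otimes V''$. Here $V_h$ and $V''$ are the spaces of $S$ and of its complement, each capped off by a disk.

\begin{proposition}\label{ideal}
If $B=V_h(q)$ is of vacuum type, then $\fg$ contains $\fsl(B)\otimes1$, acting by zero on the orthogonal complement of $B\otimes V''$.
\end{proposition}

\begin{proof}
Let $V(S;e)$ be the space of $S$ with boundary color $e$. Consider the reductive Lie algebra defined by the twists of $S$ acting on $\mathbb V=\bigoplus_eV(S;e)$. By proposition \ref{dense}, it has a unique simple ideal $\mathfrak s_q$ acting non-trivially on $B$, and $\mathfrak s_q\cong\fsl(B)$. We must show that $\mathfrak s_q$ acts trivially on the rest of $\mathbb V$.

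Put $n=\dim B$ and $D=\dim V_h$. The Verlinde formula gives $D\geq2(r^3/20)^{h-1}>4r\,16^h$ and $\dim V(S;e)\le d_eD\le rD/2$. The dimension formulas for the bricks \cite{AM,BHMV} give $n\geq4^{-h}(D-(r/2)^{h-1})$, and so $n-1\geq4^{-h}D/2$. Hence $\dim V(S;e)<n(n-1)/2$. The only non-trivial irreducible representations of $\fsl(B)$ below this dimension are $B$ and $B^*$. So
$$\mathbb V=(B\otimes X_+)\oplus(B^*\otimes X_-)\oplus(\text{trivial}).$$
Let $q$ be adapted to $H$, and put $U_+=v_{0,q}\otimes X_+$ and $U_-=v_{0,q}^*\otimes X_-$. These are eigenspaces of the element of $\mathfrak s_q$ given by the traceless part of the projector onto $\C v_{0,q}$. So they are preserved by $\H^0$, by the $\tau_\g$, and by the squares of the meridian twists.

Suppose $U_\pm\not\subset\N$. By proposition \ref{span}(ii), a special vector occurs in $U_\pm$, and it has two handles of color $0$. Apply lemma \ref{small} to a chord made from the first, to get an edge of color $2$. Then apply it to a chord of that edge made from the second. We obtain non-separating meridians $\g_1,\g_2,\g_3$, bounding a pair of pants, on which both colorings $(2,2,0)$ and $(2,2,2)$ occur in $U_\pm$.

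Let $w\in B$ be a joint eigenvector of the $T_{\g_i}^2$, orthogonal to $v_{0,q}$, with eigenvalues $\mu_i$. A root vector of $\mathfrak s_q$ maps $U_+$ isomorphically to $w\otimes X_+$, and the opposite one maps $U_-$ to $w^*\otimes X_-$. These maps preserve the parities of the colors, and multiply the eigenvalues of $T_{\g_i}^2$ by $\mu_i^{\pm1}$. We show that this produces eigenvalues which do not exist.

First let $r$ have an odd prime factor $\ell$. Every even color $c$ appears on $\g_3$ in $B$: use a core vector, or, if $c=k/2$, a core with a chord of color $2$ next to an arc of color $c-2$. Since $\theta_{2y}=e^{2\pi i\,y(y+1)/r}$, the set $Y=\{y(y+1)\}\subset\Z/\ell$ satisfies $\pm Y\subset Y$ and $2\pm Y\subset Y$. So $Y+2=Y$, which is impossible because $Y$ has $(\ell+1)/2$ elements.

Now let $r$ be a power of $2$. Then $y(y+1)$ takes every even value mod $r$, so there is an even color $c\neq0,k$ with $\theta_c^{\pm2}\theta_2^2=1$. Take for $w$ the projection of a core vector with colors $(c,c,0)$. We obtain an admissible triple of even colors whose squared twists are $(1,1,\theta_2^2)$. Its first two colors must lie in $\{0,k\}$, hence so does the third. This contradicts $\theta_2^2\neq1$.

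Thus $U_\pm\subset\N$. So $\mathfrak s_q$ acts trivially on $V(S;e)$ for $e\neq0$. If it acts non-trivially on a brick $V_h(q')$, then $q'$ is adapted to every handlebody to which $q$ is adapted. In that case $\mathfrak s_{q'}=\mathfrak s_q$, so the converse holds as well. Every class on which $q=1$ is a meridian class of such a handlebody. Hence $q'=q$.
\end{proof}

\begin{proposition}\label{ops}
Let $\mathcal A\subset\operatorname{End}(V'')$ be the unital algebra generated by the $z_\g^2$, for $\g$ disjoint from $S$. Then $\fg\supset\fsl(B)\otimes\mathcal A$.
\end{proposition}

\begin{proof}
Let $x\in\operatorname{End}(V_h)$ send $v_{0,q'}$ to $v_{2,q'}$ for all $q'$ adapted to $H$, and vanish on $\N^\perp$. Write $x$ also for $x\otimes1$. By proposition \ref{ideal}, $x$ and $x^*$ lie in $\fg$. Let $\delta$ be a band sum of $\g$ and the meridian of the core, and put $y=T_\delta xT_\delta^{-1}\in\fg$. Since $(x^*)^2=0$, we have $x^*yx^*=-\frac12[x^*,[x^*,y]]\in\fg$.

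Let $w\in V''$ have color $c$ along $\g$. Then $T_\delta$ multiplies $v_0\otimes w$ by $\theta_c$. The vector $v_2\otimes w$ is $e^s_0$ in a summand $V(2,2,c,c)$ with $t=\delta$. By (\ref{fus}) and the value of the Hopf link,
$$\langle T_te^s_0,e^s_0\rangle=\sum_j\frac{d_j\theta_j}{d_2d_c}=\frac{\theta_2\theta_c}{d_2}\Bigl(4\cos^2\frac{\pi(c+1)}r-1\Bigr).$$
All our operators commute with the involutions of $S$. Hence
$$x^*yx^*=\theta_2d_2^{-1}\;x^*\otimes(z_\g^2-1).$$
Taking brackets with $\fsl(B)\otimes1$ gives $\fsl(B)\otimes z_\g^2\subset\fg$. Products are obtained from the identity $[e_{12}\otimes f,e_{23}\otimes f']=e_{13}\otimes ff'$ for matrix units.
\end{proof}

\noi{\bf Note.} The eigenvalue of $z_\g^2$ determines the color $c$ up to $c\mapsto k-c$. In particular $\mathcal A$ contains the $\tau_\g$.

\medskip
We also need a form of the usual bridging argument for unitary groups.

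\begin{lemma}\label{grow}
If $\fsl(F)\subset\fg$ and $\dim F\geq3$, then $\fsl(W)\subset\fg$, where $W$ is the $\fg$-module generated by $F$.
\end{lemma}

\begin{proof}
Enlarge $F$ inside $W$ until it is maximal with this property. The space $\operatorname{Hom}(F,F^\perp)$ is an isotypic component of $\operatorname{End}(V(\S))$ under $\fsl(F)$. So if $\fg$ did not preserve $F$, it would contain $\operatorname{Hom}(F,\C w)$ for some non-zero $w\perp F$. It would also contain the adjoints, and hence $\fsl(F\oplus\C w)$.
\end{proof}

\section{The odd and the twisted bricks.}\label{rest}

We can now prove theorem \ref{skein}. For untwisted bricks of vacuum type and $g\geq4$, it is proposition \ref{ideal} with $S$ the complement of a disk.

\noi{\bf The odd bricks.} Let $k\equiv2$ mod $4$, let $q$ be odd, and let $g\geq5$. Split $\S$ into a handle on which $q$ is odd and a subsurface $S$ on which it is even. In the space $V''$ of the torus, the projection of $v_1$ to the odd brick spans a joint eigenspace of elements of $\mathcal A$. So proposition \ref{ops} gives $\fsl(F)\subset\fg$ for a subspace $F\cong B$ of $V(q)$ containing $v_{1,q}$.

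No handlebody is adapted to $q$. By proposition \ref{span}(i), $V(q)$ is therefore spanned by projections of core vectors of color $1$. The class mod $2$ of their cores is determined by the values of $q$ on the meridians. By lemma \ref{link}, $v_{1,q}$ generates $V(q)$, and lemma \ref{grow} applies. This completes the untwisted case, for $g\geq5$.

\noi{\bf The twisted bricks.} Let $\S$ have one point of color $k$, and let $g\geq6$. For an unmarked one-holed torus $P\subset\S$, let $F(P)$ be the summand of $V$ on which $\partial P$ has color $k$. The space $V(P;k)$ is a line, spanned by a loop of color $k/2$. So $F(P)$ is a copy of the untwisted space of genus $g-1$. Call $P$ {\em suitable} for $q$ if $q=(-1)^{k/2}$ on its three non-zero classes. In that case $F(P,q)=F(P)\cap V(q)$ is an untwisted brick of genus $g-1$. Otherwise it is zero.

Every subsurface of genus two contains a suitable torus. Indeed, on a symplectic space of dimension four over $\Z/2$, the kernel of a character contains a hyperbolic plane, and a quadratic form has an anisotropic plane. In particular, all twisted bricks in genus at least three are non-zero.

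Let $P$ be suitable, and let $W(P)$ be the $\fg$-module generated by $F(P,q)$. We claim that
\begin{equation}\label{WP}
\fsl(W(P))\subset\fg .
\end{equation}
By the untwisted case, $F(P,q)$ is irreducible under the Lie algebra of a subsurface of genus $g-1$. By lemma \ref{grow}, it is enough to find $F\subset F(P,q)$ of dimension at least $3$ with $\fsl(F)\subset\fg$. If $F(P,q)$ is of vacuum type, this is proposition \ref{ideal}.

If $F(P,q)$ is odd, split off a second handle on which $q$ is odd. Let $S$ consist of the remaining $g-2$ handles, so that $V''$ is the twisted space of genus two. In $V''$, prescribe the colors $\{1,k-1\}$ on the meridian of the second handle, and the values of all $\tau_\g$. We check that this defines a line. Use the dumbbell graph with the leg $k$ attached to the loop of $P$. The involution along the second loop exchanges its colors $1$ and $k-1$. The stem has color $0$ or $2$, so by parity both arcs of the first loop have color $k/2$. We are left with $V(1,1,k/2,k/2)$. The involution along the first loop exchanges $e^t_{k/2-1}$ and $e^t_{k/2+1}$, so its eigenspaces there are lines. Proposition \ref{ops} now gives the required $F$, and (\ref{WP}) is proved.

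Next, $W(P)$ does not depend on $P$. If $P$ and $P'$ are disjoint and suitable, then $F(P,q)\cap F(P',q)$ is a twisted brick of genus $g-2$. It is non-zero, so $W(P)=W(P')$. Two suitable tori in one subsurface of genus two are both disjoint from a third. So it suffices to know that the graph of unmarked one-holed subsurfaces of genus two, joined when disjoint, is connected. The mapping class group is transitive on its vertices. All Humphries generators but one preserve the union $Y$ of the first two handles. The remaining one moves $Y$ inside the first three handles, so that $Y$ and its image are both disjoint from the last two. This proves connectedness.

It remains to show that the $F(P)$ span $V$. Suppose their orthogonal complement $U$ is non-zero. It is $G$-invariant, hence stable for every handlebody.

Assume first that an odd color occurs in $U$ on a non-separating curve $\g$. Let $a$ be the least such color, and choose $H$ with $\g$ as a meridian. Lemma \ref{step}, applied to $\S$ cut along $\g$, shows that $(a,0)$ occurs. If $a\geq3$, lemma \ref{aaaa} gives a chord of even color $c$ with $0<c<a$. The arc next to this chord is a non-separating channel of a summand $V(a,a,c,c)$. Lemma \ref{aabb} then gives a smaller odd color. So $a=1$. Applying lemma \ref{step} with $b=1$ repeatedly, we find a special vector of color $1$ occurring in $U$. If no odd color occurs, then every $\tau_\g$ is the identity on $U$, and a special vector of color $2$ occurs by proposition \ref{span}(ii).

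In either case, erase the edges of color $0$. We may take the remaining graph to be a circle, carrying the leg $k$ and a chord of color $a\in\{1,2\}$. The three arcs have colors $x,x',k-x$, starting from the leg. If $a=2$, these colors are even. So is $k/2$, because the $\tau_\g$ can all be $1$ only when $4$ divides $k$. Admissibility then shows, for both values of $a$, that $x$ or $x'$ equals $k/2$. Sliding the leg across one end of the chord if necessary, we may assume $x=k/2$.

So $U$ projects to an invariant subspace of $V(a,a,k/2,k/2)$. The vector $e^s_0$ lies in some $F(P)$, so this subspace is orthogonal to it. For $a=1$ this contradicts irreducibility. For $a=2$, every eigenvector of $T_t$ in the subspace is supported on $k/2\pm2$, by (\ref{fus}). The involution along the circle exchanges these two colors and fixes $e^s_0$. So it acts as $-1$ on a vector with this support which is orthogonal to $e^s_0$. This contradicts $\tau_\g=1$ on $U$.

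Hence $U=0$, and $W(P)=V(q)$ for every suitable $P$. By (\ref{WP}), theorem \ref{skein} is proved. \qed

\end{document}
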